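\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Rep}{\mathsf{Rep}}
\DeclareMathOperator{\Corep}{\mathsf{Corep}}
\DeclareMathOperator{\Sym}{\mathsf{Sym}}
\DeclareMathOperator{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\Pro}{\mathsf{Pro}}
\DeclareMathOperator{\soc}{\mathsf{soc}}
\DeclareMathOperator{\ad}{ad}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
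\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\PaB}{\mathsf{PaB}}
\newcommand{\Ch}{\mathsf{CD}}

\begin{document}

\title{Braided tensor categories with the Chevalley property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, we classify braided tensor categories with the Chevalley property
in terms of their semisimple part $\B$, a pronilpotent Lie algebra in the symmetric center of $\B$,
and two tensors. We assume neither a fiber functor, nor finiteness, nor moderate growth.
For finite categories the data reduce to a braided fusion category and an odd transparent object
with a bilinear form. In particular, we obtain all pointed braided tensor categories and all
braided tensor functors between them, extending theorems of Joyal and Street and of Bontea and Nikshych.
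\end{abstract}

\maketitle

\section{Introduction}

The ground field $k$ is algebraically closed and has characteristic $0$. Tensor categories and tensor
functors are understood as in \cite{EGNO15}, so objects have finite length and functors are exact.
Categories are not required to be finite unless this is stated.

A tensor category has the {\em Chevalley property} if tensor products of simple objects are
semisimple. Its semisimple objects then form a tensor subcategory. Every pointed category has this property.

Pointed semisimple braided categories correspond to quadratic forms on abelian groups, by a theorem of Joyal
and Street \cite{JS93}. Bontea and Nikshych \cite{BN17} classified the pointed braided tensor categories that are
finite and admit a fiber functor. Their proof relies on the structure theory of pointed Hopf algebras.
Without a fiber functor, quiver methods were applied by Huang and Liu \cite{HL10} to pointed braided categories
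and by Yu \cite{Yu26} to finite integral braided categories with the Chevalley property. They give restrictions on the Ext quiver
and classification results in finite representation type. For the symmetric case see \cite{AEG01, De02}.
Etingof and Gelaki \cite{EG08} classified {\em quasisymmetric} categories, i.e., braided categories of moderate growth
in which any two simple objects centralize each other.

We treat all braided tensor categories with the Chevalley property. The parameters are {\em metric data}
$(\B,\uu,\delta,r)$. Here $\B$ is a semisimple braided tensor category, $\uu$ is a pronilpotent Lie algebra in
the symmetric center $\Z_{sym}(\B)$, the family $\delta_Y:Y\to Y\ot\uu$, $Y\in\B$, is a derivation of the tensor product
with central values, and $r:\one\to\uu\ot\uu$ is a symmetric tensor whose failure to be invariant is prescribed by $\delta$
(Definition~\ref{datum}). The pair $(\delta,r)$ defines an endomorphism $t$ of the tensor product on the category
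$\Rep_\B(\uu)$ of nilpotent $\uu$-modules in $\B$. Fix a Drinfeld associator $\Phi$. Let $\C(\B,\uu,\delta,r)$
be the category $\Rep_\B(\uu)$ with its associativity constraint $a$ and braiding $c$ replaced by
\begin{equation}
\label{deform}
a\circ\Phi(t_{12},t_{23})\qquad\text{and}\qquad c\circ e^{t/2}.
\end{equation}

\begin{theorem}
\label{Thm 1}
For every metric datum, $\C(\B,\uu,\delta,r)$ is a braided tensor category with the Chevalley property and with semisimple part $\B$.
Every braided tensor category with the Chevalley property is equivalent to one of these, and its
metric datum is unique up to isomorphism.
\end{theorem}

Call a braided tensor functor {\em admissible} if it takes semisimple objects to semisimple ones. Equivalences are admissible,
and so are all braided tensor functors between pointed categories or between finite categories with the Chevalley property.

\begin{theorem}
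\label{Thm 2}
Braided tensor categories with the Chevalley property and isomorphism classes of admissible functors form a category
equivalent to the category of metric data.
\end{theorem}

For finite categories the Lie bracket, $\delta$, and the associator $\Phi$ all disappear. A symmetric fusion category $\E$
has the form $\Rep(K,z)$ for a finite group $K$ and a central element $z$ with $z^2=1$ \cite{De02}. We write $\E_-$ for the subcategory
of objects on which $z$ acts by $-1$.

\begin{theorem}
\label{Thm 3}
Up to equivalence, the finite braided tensor categories with the Chevalley property are precisely the categories
\[
\C(\B,V,r):=\big(\Corep_\B(\Sym V),\ c\circ e^{t/2}\big),
\]
where $\B$ is a braided fusion category, $V\in\Z_{sym}(\B)_-$, the morphism $r:V\ot V\to\one$ satisfies $r\circ c_{V,V}=r$,
and $t$ contracts the linear parts of two coactions by means of $r$.
Isomorphism classes of braided tensor functors $\C(\B,V,r)\to\C(\B',V',r')$ correspond bijectively to isomorphism classes
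of pairs $(G,f)$, where $G:\B\to\B'$ is a braided tensor functor and $f:G(V)\to V'$ satisfies $r'\circ(f\ot f)=G(r)$.
\end{theorem}

The categories of \cite{BN17} are those for which $\B$ is pointed and has a fiber functor. In that case our
description of equivalences makes a small correction to \cite[Theorem 1.2]{BN17}, see Remark~\ref{correction}.

The idea of running Drinfeld's construction \cite{Dr90} backwards, with nilpotency in place of a formal parameter,
is taken from \cite{EG08}. That paper covers the case of Theorem~\ref{Thm 1} in which $\B$ is symmetric and of moderate growth,
as well as some categories without the Chevalley property. Its method requires pure braids to act unipotently, which
fails in our setting. The main new step is Proposition~\ref{s exists}. It splits the action of pure braids into two commuting factors,
one coming from $\B$ and one unipotent. Drinfeld's construction is then applied to the second factor only.

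The classification is relative to $\B$, which is arbitrary. For pointed categories $\B$ is known, so the answer is
explicit. We prove nothing in characteristic $p$, where $\Rep(\mathbb{Z}/p\mathbb{Z})$ already violates
Theorem~\ref{Thm 3}; see \cite{YWZ26} for recent work on braided categories with one simple object.

Here is the plan of the paper.

Section~\ref{Prelim} collects facts about the Chevalley property, braids, and Lie algebras.

In Section~\ref{Data} we define metric data and construct $\C(\B,\uu,\delta,r)$.

In Section~\ref{Split} we characterize the undeformed categories $\Rep_\B(\uu)$.

Theorems~\ref{Thm 1} and~\ref{Thm 2} are proved in Section~\ref{Main}, and Theorem~\ref{Thm 3} in Section~\ref{Finite}.

Section~\ref{Center} deals with symmetric centers and ribbon structures in the finite case, and Section~\ref{Pointed} with pointed categories.

\section{Preliminaries}
\label{Prelim}

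\subsection{The Chevalley property}

Put $\mu_{X,Y}=c_{Y,X}c_{X,Y}$. An object $X$ {\em centralizes} $Y$ if $\mu_{X,Y}=\id$, and it is {\em transparent}
if it centralizes all objects. Transparent objects form the symmetric center $\Z_{sym}$.
We suppress associativity constraints when only one is in use.

By a {\em Chevalley category} we mean a braided tensor category $\C$ with the Chevalley property.
We attach to it three tensor subcategories:
\begin{itemize}
\item $\B$, the category of semisimple objects;
\item $\E=\Z_{sym}(\B)$;
\item $\D$, the category of objects all of whose composition factors lie in $\E$.
\end{itemize}
Let $I\in\Ind(\C)$ be the injective hull of $\one$. For $W,Y\in\B$ and $N\in\Ind(\C)$ we have
$\Hom(W,N\ot Y)\cong\Hom(W\ot Y^*,N)$, and $W\ot Y^*$ is semisimple. Hence
\begin{equation}
\label{socle}
\soc(N\ot Y)=\soc(N)\ot Y,\qquad Y\in\B.
\end{equation}

A version of the first part of the next lemma for finite integral categories appears in \cite[Proposition 5.30]{Yu26}.

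\begin{lemma}
\label{basic}
\begin{enumerate}
\item[(i)] $I$ belongs to $\Ind(\D)$.
\item[(ii)] For $X\in\C$ the object $I\ot X$ is injective, and $X$ embeds in $\soc(X)\ot M$ for some $M\in\D$.
\item[(iii)] Let $Y,Y'\in\B$ and $M,M'\in\D$. Every morphism $Y\ot M\to Y'\ot M'$ has the form $(\id\ot g)(f\ot\id)$
with $f:Y\to Y'\ot Z$, $g:Z\ot M\to M'$, and $Z\in\E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $0\to\one\to M\to X\to0$ be non-split with $X$ simple, and let $Y\in\B$. The endomorphism $\mu_{M,Y}-\id$ of $M\ot Y$
kills $\one\ot Y$, so it factors through the semisimple object $X\ot Y$. By \eqref{socle} its image lies in $\one\ot Y$.
Thus it induces zero on $X\ot Y$, which shows that $X\in\E$.

If $X\notin\E$ is simple and $Z\in\E$, then $X\ot Z^*$ has no simple summand in $\E$. Therefore
$\Ext^1(X,Z)=\Ext^1(X\ot Z^*,\one)=0$, and so $\Ext^1(X,-)$ vanishes on $\D$. Now let $N\subset I$ have finite length and let $N'$ be its largest
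subobject in $\D$. A simple subobject of $N/N'$ would lie outside $\E$ and would lift to $\soc(N)\subset\one$. Hence $N=N'$.

(ii) The functor $\Hom(-,I\ot X)\cong\Hom(-\ot X^*,I)$ is exact. By \eqref{socle}, $I\ot\soc(X)$ is an injective hull of $\soc(X)$,
so it contains $X$. Now use (i) and the braiding.

(iii) By duality the morphism corresponds to a morphism $Y'^*\ot Y\to M'\ot M^*$. Its image $Z$ lies in $\B\cap\D=\E$.
\end{proof}

Objects $Y\ot M$ with $Y\in\B$ and $M\in\D$ will be called {\em standard}.

\begin{lemma}
\label{extend}
Let $F$ be a functor on $\C^n$, exact in each variable. A natural endomorphism of the restriction of $F$ to the full subcategory
of tuples of standard objects extends uniquely to $F$.
\end{lemma}
\begin{proof}
We may treat one variable at a time. By Lemma~\ref{basic}(ii) any $X$ is the kernel of a morphism $S\to S'$ of standard objects,
so the given endomorphism of $F(S)$ preserves $F(X)$. Let $f:X\to X_1$ be a morphism and $X_1\subset S_1$ with $S_1$ standard. Embed the pushout of
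$S\leftarrow X\to S_1$ in a standard object $S_2$. Then $S_1\to S_2$ is injective and $S\to S_2$ extends $f$. This gives
naturality and, for $f=\id$, independence of the choice of $S$.
\end{proof}

\begin{lemma}
\label{rigid}
Let $a',c'$ be constraints for the tensor product of a Chevalley category $\C$ that satisfy the pentagon and hexagon axioms and agree with $a,c$ on $\B$.
Then $(\C,\ot,a',c')$ is a Chevalley category with the same $\B$, $\E$, and $\D$.
\end{lemma}
\begin{proof}
Being a unit object does not depend on the associativity constraint \cite[Definition 2.1.1]{EGNO15}, so only rigidity needs proof.
Form the zigzag compositions $z:X\to X$ and $z':X^*\to X^*$ from the old evaluation and coevaluation and the new constraints.
They are natural in $X$ and equal to the identity for simple $X$, so they are invertible. Since
$\mathrm{ev}\circ(\id\ot z)=\mathrm{ev}\circ(z'\ot\id)$, replacing $\mathrm{ev}$ by $\mathrm{ev}\circ(\id\ot z^{-1})$ turns both into identities.
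Duals on the other side exist because of the braiding.
\end{proof}

\subsection{Braids, chord diagrams, and associators}
\label{operads}

Let $B_n\supset P_n$ be the braid group and the pure braid group, with their usual generators $\sigma_i$ and $A_{ij}$.
For $n\geq1$ let $\PaB(n)$ be the groupoid whose objects are parenthesized words containing each of the letters $1,\dots,n$ once,
and whose morphisms are braids joining equal letters. Each object has automorphism group $P_n$. Substitution into the $i$-th
strand, denoted $\circ_i$, makes $\PaB$ an operad.

If $\C$ is a category with a bifunctor $\ot$, then a word $p$ defines a functor $p:\C^n\to\C$. An {\em action} of $\PaB$ assigns to each
$\beta:p\to q$ an isomorphism of functors $\rho(\beta):p\to q$, compatibly with composition, relabelling, and the operations $\circ_i$.
By the coherence theorem \cite{JS93}, \cite[Chapter 6]{Fr17}, actions are the same as pairs $(a,c)$ satisfying the pentagon and hexagon axioms.
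A functor $F$ with $F(\one)\cong\one$ and an isomorphism $F(-)\ot F(-)\cong F(-\ot-)$ is braided monoidal exactly when it intertwines the actions.

Let $\mathfrak{t}_n$ be the Lie algebra with generators $t_{ij}=t_{ji}$, $1\le i\ne j\le n$, and relations
$[t_{ij},t_{lm}]=0$ and $[t_{ij},t_{il}+t_{jl}]=0$ for distinct indices. Let $\Ch(n)$ be the prounipotent group of its degree completion.
These groups form an operad, in which substitution into the $i$-th strand replaces $t_{ij}$ by the sum of $t_{i'j}$ over the new strands $i'$.
The operad $\PaB\times\Ch$ has the same objects as $\PaB$, and its actions are defined in the same way.

\begin{theorem}[{\cite{Dr90}; see \cite{Ba98} and \cite[Chapter 10]{Fr17} for this form}]
\label{Drinfeld}
There are a series $\Phi(x,y)$ over $k$, which is the exponential of a Lie series without linear term, and a morphism of operads
$\zeta:\PaB\to\Ch$ taking the braiding to $e^{t_{12}/2}$ and the associativity morphism to $\Phi(t_{12},t_{23})$.
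For every word $p$ of length $n$, the homomorphism $\zeta:P_n=\Aut(p)\to\Ch(n)$ is the prounipotent completion of $P_n$ over $k$.
\end{theorem}

We fix $\Phi$ and $\zeta$. Let $\C$ be a Chevalley category. Call an endomorphism of the functor $p$ {\em small} if it vanishes on $\B^n$.
Small endomorphisms form an ideal $J_p$. It acts nilpotently on each $p(X_1,\dots,X_n)$, as one sees from composition series of the $X_i$.
So every homomorphism $u:P_n\to1+J_p$ has the form $\hat u\circ\zeta$, where
$\hat u:\Ch(n)\to1+J_p$ is the exponential of a unique Lie homomorphism $\mathfrak{t}_n\to J_p$. Such homomorphisms $\hat u$ will also be called small.
Since $\zeta(P_n)$ is Zariski dense, an equality between them can be checked on $\zeta(P_n)$.

\subsection{Pronilpotent Lie algebras in the symmetric center}

Let $\B$ be a semisimple braided tensor category and $\E=\Z_{sym}(\B)$. Transparent factors can be moved through a tensor product
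unambiguously, and we do this without mention. A {\em pronilpotent Lie algebra} in $\E$ is a filtered inverse limit $\uu\in\Pro(\E)$
of nilpotent Lie algebras in $\E$. Put $V=\uu^*\in\Ind(\E)$. For $X,Y\in\B$ we identify morphisms
$\uu^{\ot m}\ot X\to Y\ot\uu^{\ot n}$ in $\Pro(\B)$ with their transposes $X\ot V^{\ot n}\to V^{\ot m}\ot Y$ in $\Ind(\B)$.
An identity containing a variable $x\in\uu$ stands for an identity of morphisms with an extra factor $\uu$ in the source.

Let $\Rep_\B(\uu)$ be the category of $X\in\B$ with a Lie action $\uu\ot X\to X$ whose iterate $\uu^{\ot n}\ot X\to X$ vanishes for large $n$.
We write $\lambda_X:X\to V\ot X$ for the transposed action. With the usual actions on tensor products and duals, and with the constraints of $\B$,
this is a braided tensor category. Its simple objects have zero action. So it is a Chevalley category with semisimple part $\B$ and with $\D=\Rep_\E(\uu)$.

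The classical correspondence between unipotent groups and nilpotent Lie algebras holds here with the same proof, which we recall.
A bialgebra $R$ in $\Ind(\E)$ is {\em conilpotent} if each subobject of finite length in $R^+=\ker\varepsilon$ is killed by an iterate of the reduced comultiplication.

\begin{proposition}
\label{Lie}
Let $R$ be a conilpotent commutative bialgebra in $\Ind(\E)$ and $V=R^+/(R^+)^2$. Then $\uu=V^*$ is a pronilpotent Lie algebra,
$R\cong\Sym V$ as an algebra, and the category $\Corep_\B(R)$ of $R$-comodules in $\B$ is $\Rep_\B(\uu)$. Every pronilpotent Lie algebra arises in this way.
\end{proposition}
\begin{proof}
By conilpotency $R$ is a union of subcoalgebras of finite length. Their images in $V$ are Lie subcoalgebras with nilpotent duals, so $\uu$ is pronilpotent.
Let $S$ be a commutative algebra in $\Ind(\E)$. In the convolution algebra $\Hom(R,S)$, which is an ordinary $k$-algebra, $\exp$ and $\log$ are
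inverse bijections between the space $\Hom(V,S)$ of derivations at $\varepsilon$ and the set $U(S)$ of algebra homomorphisms.
By Yoneda's lemma $R\cong\Sym V$, and the product in $U(S)$ is given by the Baker--Campbell--Hausdorff series.
Conversely, for nilpotent $\uu\in\E$ this series defines a group law on $\Hom(\uu^*,S)$, and hence a comultiplication on $\Sym\uu^*$.
Filtering by the lower central series shows that it is conilpotent. For general $\uu$ take the direct limit.

Again by Yoneda's lemma, a coaction on $X\in\B$ is an $S$-linear action of $U(S)$ on $S\ot X$, natural in $S$. Its linear part is a nilpotent action of $\uu$,
and $\exp(x)$ acts by the exponential of the action of $x$. Conversely, a nilpotent action of $\uu$ exponentiates to an action of $U(S)$
by the Baker--Campbell--Hausdorff formula.
\end{proof}

A natural family $\nu_X$ is {\em additive} if $\nu_{X\ot X'}=\nu_X\ot\id+\id\ot\nu_{X'}$.

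\begin{lemma}
\label{Yoneda}
Let $G:\B\to\B'$ be a braided tensor functor with $\B'$ semisimple.
\begin{enumerate}
\item[(i)] Let $W,W'\in\Ind(\B')$ centralize $G(\E)$. Let $\nu_M:W\ot G(M)\to W'\ot G(M)$ be natural and additive in $M\in\Rep_\E(\uu)$ and zero for $M\in\E$.
Then $\nu_M=(f\ot\id)(\id\ot G(\lambda_M))$ for a unique $f:W\ot G(V)\to W'$.
\item[(ii)] A tensor automorphism of the functor $\Rep_\B(\uu)\to\B'$, $X\mapsto G(X)$, that is the identity on $\B$ is the action of $e^x$
for a unique $x\in\Hom(\one,G(\uu))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $\Rep_\E(\uu)=\Corep_\E(R)$ and extend $\nu$ to ind-objects. The coaction $\Delta_M:M\to R\ot M$ is a morphism of comodules
when the last factor has the trivial coaction, and on its target $\nu$ equals $\nu_R\ot\id$. Applying $\varepsilon$ gives
\[
\nu_M=(f_0\ot\id)(\id\ot G(\Delta_M)),\qquad f_0=(\id\ot G(\varepsilon))\,\nu_R:W\ot G(R)\to W'.
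\]
The case $M=R$ shows that $f_0$ is the only morphism satisfying the first equality. Additivity and naturality with respect to the multiplication
$R\ot R\to R$ show that $f_0$ is a derivation at $\varepsilon$. So it factors through $W\ot G(V)$.

(ii) The same argument produces an algebra homomorphism $f_0:G(R)\to\one$, and we put $x=\log f_0$. The automorphism agrees with $e^x$ on $\B$ and on $\D$,
hence on standard objects, hence everywhere.
\end{proof}

\section{Metric data and infinitesimal braidings}
\label{Data}

\subsection{The category of metric data}

\begin{definition}
\label{datum}
A {\em metric datum} $(\B,\uu,\delta,r)$ consists of a semisimple braided tensor category $\B$, a pronilpotent Lie algebra $\uu$ in $\Z_{sym}(\B)$,
morphisms $\delta_Y:Y\to Y\ot\uu$ natural in $Y\in\B$, and a morphism $r:\one\to\uu\ot\uu$, such that for $x\in\uu$
\begin{gather}
\delta_{Y\ot Y'}=\delta_Y\ot\id+\id\ot\delta_{Y'},\qquad c_{\uu,\uu}\circ r=r,\label{M1}\\
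(\id\ot\ad_x)\,\delta_Y=0,\label{M2}\\
(\ad_x\ot\id+\id\ot\ad_x)\,r=(\id+c_{\uu,\uu})\,\delta_\uu(x).\label{M3}
\end{gather}
In \eqref{M3}, $\delta$ is extended to pro-objects by naturality.
\end{definition}

A morphism $(\B,\uu,\delta,r)\to(\B',\uu',\delta',r')$ is represented by a braided tensor functor $G:\B\to\B'$ and a Lie algebra homomorphism
$\varphi:\uu'\to G(\uu)$ such that
\begin{equation}
\label{morphism}
G(\delta_Y)=(\id\ot\varphi)\,\delta'_{G(Y)},\qquad G(r)=(\varphi\ot\varphi)\,r'.
\end{equation}
Two pairs $(G_1,\varphi_1)$ and $(G_2,\varphi_2)$ represent the same morphism if
\begin{equation}
\label{relation}
\varphi_2=\eta_\uu\circ e^{\ad x}\circ\varphi_1
\end{equation}
for some isomorphism of tensor functors $\eta:G_1\to G_2$ and some $x\in\Hom(\one,G_1(\uu))$.
Composition is given by $(G',\varphi')(G,\varphi)=(G'G,\,G'(\varphi)\varphi')$.

\subsection{Infinitesimal braidings}

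The next notion is due to Cartier \cite{Ca93} for symmetric categories, where (iii) is vacuous. Braided versions of (i) and (ii) are studied in \cite{ABSW23}.

\begin{definition}
\label{inf}
An {\em infinitesimal braiding} on a Chevalley category $\A$ is a small natural endomorphism $t_{X,Y}$ of $X\ot Y$ such that
\begin{enumerate}
\item[(i)] $c_{X,Y}\,t_{X,Y}=t_{Y,X}\,c_{X,Y}$;
\item[(ii)] $t_{X,Y\ot Z}=t_{X,Y}\ot\id+(c_{X,Y}^{-1}\ot\id)(\id\ot t_{X,Z})(c_{X,Y}\ot\id)$;
\item[(iii)] $\mu_{X,Y}\ot\id_Z$ commutes with $\id_X\ot t_{Y,Z}$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{product action}
Infinitesimal braidings on $\A$ correspond bijectively to actions $\Theta$ of $\PaB\times\Ch$ such that $\Theta(-,1)$ is the given action $\rho$ of $\PaB$
and all homomorphisms $\Theta(\id_p,-)$ are small. The endomorphism $t$ is the action of $t_{12}\in\mathfrak{t}_2$.
\end{lemma}
\begin{proof}
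Given $\Theta$, conditions (i) and (iii) hold because the two factors commute, and (ii) is the substitution rule for $t_{12}$. For the same reasons $t$ determines $\Theta$.

Conversely, let $t$ be given. For letters $i\ne j$ of a word $p$ of length $n$, choose a braid $\beta$ from $p$ to a word ending in $i,j$, and let $t_{ij}$
act on $p$ by $\rho(\beta)^{-1}(\id\ot t)\rho(\beta)$. The braids preserving the set of the last two positions are generated by
$B_{n-2}\times B_2$ and $\sigma_{n-2}^2$. By (i) and (iii) they intertwine $\id\ot t$. So $t_{ij}=t_{ji}$ is independent of $\beta$, and it is intertwined by all braids.
If $i,j$ are adjacent in $p$, then $t_{ij}=\id\ot t\ot\id$ by naturality of $c$. This gives $[t_{ij},t_{lm}]=0$.
Condition (ii) reads $t_{X,Y\ot Z}=t_{12}+t_{13}$. It gives compatibility with substitutions and, by naturality of $t$, the relation $[t_{23},t_{12}+t_{13}]=0$.
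Thus $\Ch(n)$ acts on $p$, and we put $\Theta(\beta,g)=\rho(\beta)\circ g$.
\end{proof}

By Theorem~\ref{Drinfeld}, $\beta\mapsto\Theta(\beta,\zeta(\beta))$ is another action of $\PaB$. Its constraints are \eqref{deform}.
By Lemma~\ref{rigid} it defines a Chevalley category, which we denote by $\A^t$.

\subsection{The categories $\C(\B,\uu,\delta,r)$}

Let $\delta$ and $r$ satisfy \eqref{M1}. For $X,X'\in\Rep_\B(\uu)$ define an endomorphism of $X\ot X'$ in $\B$ by
\begin{equation}
\label{t formula}
t_{X,X'}=r_{12}+\delta_{12}+\delta_{21}.
\end{equation}
Here $r_{12}$ is the action of the two legs of $r$ on $X$ and $X'$. The term $\delta_{12}$ is $\delta_X$ followed by the action of the resulting factor $\uu$ on $X'$,
and $\delta_{21}$ is defined in the same way with the roles of $X$ and $X'$ exchanged.

\begin{proposition}
\label{all t}
Formula \eqref{t formula} is a bijection from pairs $(\delta,r)$ satisfying \eqref{M1}--\eqref{M3} to infinitesimal braidings on $\Rep_\B(\uu)$.
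\end{proposition}
\begin{proof}
Assume \eqref{M1}. Then $t$ is natural and vanishes on $\B\times\B$. In each of its terms, one of the two objects emits a transparent factor $\uu$ and the other absorbs it.
Naturality of the braiding of $\B$ therefore gives conditions (i) and (iii) of Definition~\ref{inf}. Condition (ii) follows from additivity of $\delta$ and of the action.

We next determine when $t$ is $\uu$-linear. Let $x_1,x_2$ be the actions of $x\in\uu$ on $X$ and $X'$. Then $[x_2,\delta_{12}]=((\id\ot\ad_x)\delta)_{12}$.
Naturality of $\delta$ with respect to $\uu\ot X\to X$, together with \eqref{M1}, gives $\delta_{12}x_1=x_1\delta_{12}+\delta_\uu(x)_{12}$. Hence
\begin{align*}
[x_1+x_2,\,t]={}&\big((\ad_x\ot\id+\id\ot\ad_x)r-(\id+c_{\uu,\uu})\delta_\uu(x)\big)_{12}\\
&+((\id\ot\ad_x)\delta)_{12}+((\id\ot\ad_x)\delta)_{21}.
\end{align*}
So \eqref{M2} and \eqref{M3} imply linearity. Conversely, suppose that $t$ is linear. For $X\in\B$ only the middle term remains, and the uniqueness in
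Lemma~\ref{Yoneda}(i) yields \eqref{M2}. Applying this uniqueness in both variables then yields \eqref{M3}.

Finally, let $t$ be any infinitesimal braiding. It is additive in each variable. For $Y\in\B$, Lemma~\ref{Yoneda}(i) gives a unique $\delta_Y$ with
$t_{Y,M}=\delta_{12}$ for all $M\in\D$. By uniqueness $\delta$ is natural and additive. The difference $t-\delta_{12}-\delta_{21}$ vanishes on $\B\times\D$ and on $\D\times\B$.
Two more applications of the lemma show that on $\D\times\D$ it equals $r_{12}$ for a unique $r$, which is symmetric by (i).
Thus \eqref{t formula} holds when each argument lies in $\B$ or $\D$. By additivity it holds on standard objects, and hence everywhere.
\end{proof}

For a metric datum we set $\C(\B,\uu,\delta,r):=\Rep_\B(\uu)^t$, with $t$ as in \eqref{t formula}.

\section{Split categories}
\label{Split}

Call a Chevalley category $\A$ {\em split} if $\D\subset\Z_{sym}(\A)$. The categories $\Rep_\B(\uu)$ are split, and we show that there are no others.
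This is a categorical Levi decomposition. Throughout the section $\A$ is split, so $\D$ is symmetric.
The first proof uses Deligne's construction of an algebra over which a given extension splits \cite[\S7]{De90}.

\begin{lemma}
\label{algebra}
The object $I$ has a commutative algebra structure with the following property: for every braided tensor functor $H:\A\to\B'$ with $\B'$ semisimple,
there is an algebra homomorphism $H(I)\to\one$.
\end{lemma}
\begin{proof}
Let $A$ be a commutative algebra in $\Ind(\D)$ with $\soc(A)=\one$, so that $A\subset I$ as an object. Suppose that $A\ne I$. Choose a simple $X\subset I/A$
and let $N\subset I$ be its preimage. Pushing out $A\ot N$ along the multiplication $A\ot A\to A$ gives an exact sequence of $A$-modules
\[
0\to A\to M\to A\ot X\to0,
\]
in which $N$ is the preimage of $\one\ot X$. Put $F_n=\Sym^n_A(M)$ and $A'=\varinjlim F_n$, where the transition maps are multiplication by $1\in A\subset M$.
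Then $A'$ is the universal commutative $A$-algebra with a morphism $N\to A'$ extending $A\to A'$.
The modules $A$ and $A\ot X$ are flat, and taking coinvariants of a symmetric group is exact. So the transition maps are injective and $F_n/F_{n-1}\cong A\ot\Sym^nX$.

We claim that $\soc(A')=\one$. The map $M\to A\ot X$ extends to an $A$-linear derivation $\partial:A'\to A'\ot X$ with $\partial(F_n)\subset F_{n-1}\ot X$.
For $n\ge1$ the induced map $A\ot\Sym^nX\to A\ot\Sym^{n-1}X\ot X$ is injective, since its composition with multiplication is $n\cdot\id$.
Assume that $\soc(F_{n-1})=\one$ and let $W\subset F_n$ be simple. By \eqref{socle}, $\partial(W)\subset\one\ot X\subset F_0\ot X$.
The injectivity just noted forces $W\subset F_1=M$. Then $W\subset N$, and so $W=\one$. The claim follows by induction.

Start with $A=\one$ and iterate $A\mapsto A'$ transfinitely, taking unions at limit ordinals. The chain is strictly increasing and each member embeds in $I$.
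The subobjects of $I$ form a set, so the process stops, at an algebra isomorphic to $I$ as an object.

An algebra homomorphism $H(A)\to\one$ extends to a morphism $H(N)\to\one$ because $\Ind(\B')$ is semisimple. The construction of $A'$ commutes with $H$,
so we obtain an algebra homomorphism $H(A')\to\one$ extending the given one. Transfinite induction finishes the proof.
\end{proof}

\begin{proposition}
\label{retraction}
The functor $\omega(X)=\soc(I\ot X)$ is a braided tensor functor $\A\to\B$ that restricts to the identity of $\B$.
Any braided tensor functor $H:\A\to\B'$ with $\B'$ semisimple is isomorphic to $H|_\B\circ\omega$ by a tensor isomorphism that is the identity on $\B$.
\end{proposition}
\begin{proof}
By Lemma~\ref{basic}(ii), $I\ot-$ takes short exact sequences to split ones, so $\omega$ is exact. By \eqref{socle} it is the identity on $\B$, so it preserves length.
The $I$-linear map
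\[
\psi_X:I\ot\omega(X)\to I\ot X
\]
extending the inclusion is a morphism of injective objects that is bijective on socles. Hence it is an isomorphism.

The algebra $I$ is commutative and transparent, so $X\mapsto I\ot X$ is a braided monoidal functor from $\A$ to $I$-modules in $\Ind(\A)$.
Its restriction to $\B$ is fully faithful, because $\Hom_I(I\ot Y,I\ot Y')=\Hom(Y,I\ot Y')=\Hom(Y,Y')$. Therefore $\omega$ has a unique braided tensor structure
making $\psi$ monoidal. For the last assertion apply $H$ to $\psi$ and change base along a homomorphism $H(I)\to\one$.
\end{proof}

Let $G:\B\to\B'$ be a braided tensor functor and $\varphi:\uu'\to G(\uu)$ a Lie algebra homomorphism. They define an admissible functor
$F_{G,\varphi}:\Rep_\B(\uu)\to\Rep_{\B'}(\uu')$, which takes $X$ to $G(X)$ with $\uu'$ acting through $\varphi$.

\begin{proposition}
\label{Levi}
\begin{enumerate}
\item[(i)] A split category $\A$ is braided equivalent to $\Rep_\B(\uu)$ for some pronilpotent Lie algebra $\uu$ in $\E$.
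\item[(ii)] Every admissible functor $\Rep_\B(\uu)\to\Rep_{\B'}(\uu')$ is isomorphic to some $F_{G,\varphi}$. Two such functors are isomorphic
as tensor functors if and only if \eqref{relation} holds for some $\eta$ and $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For $Y\in\B$ we have $\Hom(\omega(X),Y)=\Hom_I(I\ot X,I\ot Y)=\Hom(X,I\ot Y)$. So the exact faithful functor $\omega:\Ind(\A)\to\Ind(\B)$
has the right adjoint $I\ot-$. By the Barr--Beck theorem, $\Ind(\A)$ is the category of comodules over the comonad $\omega(I\ot-)=R\ot-$, where $R=\omega(I)$
is a commutative algebra in $\Ind(\E)$. The adjunction is monoidal and commutes with tensoring by objects of $\B$. Hence $R$ is a bialgebra,
and $\omega$ induces a braided equivalence $\A\cong\Corep_\B(R)$. The regular comodule $R$ is a union of iterated extensions of trivial comodules,
so $R$ is conilpotent. Now apply Proposition~\ref{Lie}.

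(ii) Let $F$ be admissible and $G=F|_\B$. Consider $F$ followed by the forgetful functor, and the forgetful functor followed by $G$.
Both are braided tensor functors to $\B'$ that restrict to $G$, so they are isomorphic by Proposition~\ref{retraction}.
We may thus assume that $F(X)=G(X)$, with an action of $\uu'$ that is natural and additive in $X$ and zero on $\B$.
By Lemma~\ref{Yoneda}(i), with $W=\one$ and $W'=(\uu')^*$, this action is given on $\D$ by a unique $\varphi:\uu'\to G(\uu)$. By uniqueness $\varphi$ preserves brackets.
The action is then given by $\varphi$ on standard objects, and hence on all objects.

An isomorphism $F_{G_1,\varphi_1}\to F_{G_2,\varphi_2}$ restricts to an isomorphism $\eta:G_1\to G_2$. By Lemma~\ref{Yoneda}(ii) it has the form $\eta\circ e^x$.
By the uniqueness in Lemma~\ref{Yoneda}(i), $\eta\circ e^x$ is $\uu'$-linear exactly when \eqref{relation} holds.
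\end{proof}

\section{Classification of Chevalley categories (Proof of Theorems~\ref{Thm 1} and~\ref{Thm 2})}
\label{Main}

\subsection{Factoring the action of pure braids}

Let $\C$ be any Chevalley category and let $\rho$ be its action of $\PaB$. Write $\sigma^2$ for the generator of $P_2$.

\begin{proposition}
\label{s exists}
For all words $p$ there are homomorphisms $s$ from $P_n=\Aut(p)$ to the group of automorphisms of the functor $p$ such that
\begin{enumerate}
\item[(a)] $\rho(\beta)s(b)\rho(\beta)^{-1}=s(\beta b\beta^{-1})$ for all morphisms $\beta$ of $\PaB$;
\item[(b)] $s(b\circ_i\id)=s(b)\circ_i\id$ and $s(\id\circ_ib)=\id\circ_is(b)$;
\item[(c)] $s(b)=\rho(b)$ on $\B^n$;
\item[(d)] $s(\sigma^2)_{M\ot Y,\,Y'\ot M'}=\id_M\ot\mu_{Y,Y'}\ot\id_{M'}$ for $Y,Y'\in\B$ and $M,M'\in\D$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the associativity constraint of $\C$ to ignore parentheses.

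(1) {\em A commutation rule.} Let $b\in P_m$, let $Y_1,\dots,Y_m,Y_m'\in\B$ and $M,M'\in\D$, and let $h:Y_m\ot M\to Y_m'\ot M'$ be any morphism. We claim that
\begin{equation}
\label{key}
(\id\ot h)(\rho(b)\ot\id_M)=(\rho(b)\ot\id_{M'})(\id\ot h)
\end{equation}
on $Y_1\ot\cdots\ot Y_m\ot M$. Write $h=(\id\ot g)(f\ot\id)$ as in Lemma~\ref{basic}(iii). Since $Z$ is transparent in $\B$, the action of $P_{m+1}$ on
$Y_1\ot\cdots\ot Y_m'\ot Z$ factors through deletion of the last strand. So $\rho(b)$ evaluated at $(Y_1,\dots,Y_m'\ot Z)$ equals $\rho(b)\ot\id_Z$.
Now \eqref{key} follows from naturality of $\rho(b)$ with respect to $f$.

(2) {\em Marked sequences.} Let $w$ be a sequence of objects, each marked either {\em heavy} or {\em light}, where heavy objects lie in $\B$ and light ones in $\D$.
Let $m$ be the number of heavy terms. For a braid $\gamma$ starting at $w$, let $\bar\gamma\in B_m$ be the result of deleting its light strands.
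Say that $\gamma$ {\em sorts} $w$ if $\bar\gamma=1$ and all heavy terms come first in the target of $\gamma$. For such $\gamma$ and $b\in P_m$ put
\[
s_w(b)=\rho(\gamma)^{-1}(\rho(b)\ot\id)\rho(\gamma).
\]
This does not depend on $\gamma$. Indeed, two choices differ by a braid on the light strands and a pure braid that becomes trivial when these strands are deleted.
Such pure braids are generated by the $A_{ij}$ with $j>m$. For $i\le m<j$, the element $A_{ij}$ is conjugate to $A_{i,m+1}$ by a braid on the light strands.
Braids on the light strands commute with $\rho(b)\ot\id$. Finally, $A_{i,m+1}=\beta^{-1}\sigma_m^2\beta$ with $\beta\in B_m$, and $\rho(\sigma_m^2)$
commutes with $\rho(\beta b\beta^{-1})\ot\id$ by \eqref{key} with $h=\mu$.

Let $\gamma:w\to w'$ be any braid. If $\gamma_1$ sorts $w$, then $(\bar\gamma\ot\id)\gamma_1\gamma^{-1}$ sorts $w'$. Therefore
\begin{equation}
\label{conj}
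\rho(\gamma)s_w(b)\rho(\gamma)^{-1}=s_{w'}(\bar\gamma b\bar\gamma^{-1}).
\end{equation}

(3) {\em Definition of $s$.} For standard objects $X_i=Y_i\ot M_i$ put $s(b)=s_w(b)$, where $w=(Y_1,M_1,\dots,Y_n,M_n)$, the $Y_i$ are heavy, and the $M_i$ are light.
Applying \eqref{conj} to the braid obtained by doubling all strands of $\beta$, we get (a) on such objects.

We must check that $s(b)$ is natural with respect to all morphisms between standard objects. By (a) it suffices to consider the last variable.
Sort $w$ by moving $M_1,\dots,M_{n-1}$ to the right end, passing them over $X_n$ as a whole. This isomorphism is natural in $X_n$, and its target is
$(Y_1,\dots,Y_n,M_n,M_1,\dots,M_{n-1})$. So naturality follows from \eqref{key}. By Lemma~\ref{extend}, $s$ extends to all objects,
and identities involving $s$ can be checked on standard ones.

(4) {\em The remaining properties.} For the first identity in (b) it is enough to double one strand, whose object is then $(Y\ot M)\ot(Y'\ot M')$.
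Consider the isomorphism $\id\ot c_{M,Y'}\ot\id$ from this object to the standard object $(Y\ot Y')\ot(M\ot M')$.
It intertwines the left side by \eqref{conj} and the right side by naturality. On its target the two sides agree, because doubling strands of a sorting braid
gives a sorting braid. In the second identity, (a) and naturality of $c$ allow us to assume that $b$ is inserted in the first position.
It then follows by sorting the terms involved in $b$ before the others.

Property (c) is the case $M_i=\one$. By naturality and \eqref{conj}, the left side of (d) is $s_w(\sigma^2)$ for $w=(M,Y,Y',M')$.
Sorting $w$ by $c_{M,Y\ot Y'}\ot\id$ gives the right side.
\end{proof}

The group $P_n$ is generated by conjugates of $\sigma_1^2$ in $B_n$. So (a), (b), and (d) determine $s$ uniquely.

\begin{lemma}
\label{s functorial}
An admissible functor $F:\C\to\C'$ intertwines the homomorphisms $s$ of $\C$ and $\C'$.
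\end{lemma}
\begin{proof}
It suffices to consider $\sigma^2$ and the objects in (d). By Lemma~\ref{basic}(ii) there are embeddings $F(M)\subset N\ot Z$ and $F(M')\subset Z'\ot N'$,
where $N,N'\in\D'$, $Z=\soc F(M)$, and $Z'=\soc F(M')$. The objects $Z,Z'$ are summands of objects of $F(\E)$.
So they centralize each other and the semisimple objects $F(Y),F(Y')$. By (d) for $\C'$, the value of $s(\sigma^2)$ at $(N\ot Z\ot F(Y),\,F(Y')\ot Z'\ot N')$ is
\[
\id_N\ot\mu_{Z\ot F(Y),\,F(Y')\ot Z'}\ot\id_{N'}=\id_{N\ot Z}\ot\mu_{F(Y),F(Y')}\ot\id_{Z'\ot N'}.
\]
Restricting to the subobjects $F(M)$ and $F(M')$ gives the result.
\end{proof}

\subsection{Reduction to split categories}

\begin{proposition}
\label{reduction}
Every Chevalley category $\C$ equals $\A^t$ for a unique split category $\A$, with the same underlying category and tensor product, and a unique infinitesimal braiding $t$ on $\A$.
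Admissible functors $\A^t\to\A'^{\,t'}$ are the same as admissible functors $\A\to\A'$ taking $t$ to $t'$.
\end{proposition}
\begin{proof}
(1) {\em Existence.} Put $u(b)=s(b)^{-1}\rho(b)$ for $b\in P_n$. By Proposition~\ref{s exists}(a),
\[
u(b)u(b')=s(b)^{-1}s(bb'^{-1}b^{-1})\rho(bb')=u(bb').
\]
By (c), $u$ takes values in $1+J_p$. It satisfies (a) and (b) because $s$ and $\rho$ do. Let $\hat u$ be its extension to $\Ch(n)$, see Section~\ref{operads}.
By density $\hat u$ satisfies (b), and
\begin{equation}
\label{hat conj}
\rho(\beta)\hat u(g)\rho(\beta)^{-1}=\hat u\big(\zeta(\beta)g\zeta(\beta)^{-1}\big).
\end{equation}
Define
\begin{equation}
\label{Theta}
\Theta(\beta,g)=\rho(\beta)\,\hat u\big(\zeta(\beta)^{-1}g\big).
\end{equation}
By \eqref{hat conj}, $\Theta$ respects composition. Every morphism of $\PaB\times\Ch$ is a composition of morphisms $(\beta,\zeta(\beta))$ and $(\id,g)$.
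On these $\Theta$ equals $\rho$ and $\hat u$, respectively, so it respects substitutions. Thus $\Theta$ is an action of $\PaB\times\Ch$.

The action $\Theta(-,1)$ agrees with $\rho$ on $\B$, so it defines a Chevalley category $\A$ by Lemma~\ref{rigid}. Lemma~\ref{product action} gives an infinitesimal braiding $t$ on $\A$,
and $\A^t=\C$ because $\Theta(\beta,\zeta(\beta))=\rho(\beta)$. For a pure braid $b$ we have $\Theta(b,1)=\rho(b)u(b)^{-1}=s(b)$.
So the squared braiding of $\A$ is $s(\sigma^2)$. Property (d) with $Y=\one$ shows that $\A$ is split.

(2) {\em Uniqueness.} Let $\C=\A^t$ with $\A$ split, and let $\Theta$ be the action attached to $(\A,t)$. Thus $\rho(\beta)=\Theta(\beta,\zeta(\beta))$.
The homomorphisms $b\mapsto\Theta(b,1)$ satisfy (a) and (b). We check (d). Since $M,M'$ are transparent in $\A$, the squared braiding of $\A$ on $(M\ot Y)\ot(Y'\ot M')$
is $\Theta(A_{23},1)$. By (a), the associativity constraint of $\C$ carries it to $\Theta(A_{23},1)$ on $M\ot((Y\ot Y')\ot M')$, which is $\id\ot\mu_{Y,Y'}\ot\id$.
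Hence $\Theta(b,1)=s(b)$. It follows that $\Theta(\id,\zeta(b))=u(b)$, so $\Theta$ is given by \eqref{Theta}.

(3) {\em Functors.} An admissible functor $\A^t\to\A'^{\,t'}$ intertwines $\rho$ and, by Lemma~\ref{s functorial}, $s$.
So it intertwines $u$, $\hat u$, and $\Theta$. Conversely, a braided functor $\A\to\A'$ taking $t$ to $t'$ intertwines $\Theta$, and hence $\rho$.
\end{proof}

\subsection{Proof of Theorems~\ref{Thm 1} and~\ref{Thm 2}}

We saw in Section~\ref{Data} that $\C(\B,\uu,\delta,r)$ is a Chevalley category with semisimple part $\B$.
Let $\C$ be any Chevalley category. By Proposition~\ref{reduction} we have $\C=\A^t$ with $\A$ split. By Proposition~\ref{Levi}(i) we may take $\A=\Rep_\B(\uu)$,
and by Proposition~\ref{all t} the endomorphism $t$ comes from a metric datum.

By Propositions~\ref{reduction} and~\ref{Levi}(ii), the admissible functors $\C(\B,\uu,\delta,r)\to\C(\B',\uu',\delta',r')$ are, up to isomorphism,
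those $F_{G,\varphi}$ that take $t$ to $t'$. Conditions \eqref{morphism} clearly suffice for this. They are also necessary. Indeed, comparing \eqref{t formula} for the two categories
on $\B\times\D$ gives the first condition, by the uniqueness in Lemma~\ref{Yoneda}(i). Comparing on $\D\times\D$ then gives the second.
The definition of an isomorphism of tensor functors does not involve the constraints $a$ and $c$. So these isomorphisms are still described by \eqref{relation}.
This proves Theorem~\ref{Thm 2}, which contains the uniqueness assertion of Theorem~\ref{Thm 1}. \qed

\section{Finite categories (Proof of Theorem~\ref{Thm 3})}
\label{Finite}

Let $(\B,\uu,\delta,r)$ be a metric datum and $V=\uu^*$. The injective hull of $Y\in\B$ in $\C(\B,\uu,\delta,r)$ is $R\ot Y$, where $R\cong\Sym V$.
So this category is finite if and only if $\B$ is a fusion category and $\Sym V$ has finite length. Writing $\E=\Rep(K,z)$, we see that the latter
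means $V\in\E_-$. Assume this from now on. Then $\uu\ot\uu$ is even and $\uu$ is odd, so the bracket is zero.

\begin{lemma}
We have $\delta=0$.
\end{lemma}
\begin{proof}
Let $N=\uu\oplus\one$. Define $N\ot Y\to Y\ot N$ as $c_{\uu,Y}$ on the first summand and $(\delta_Y,\id_Y)$ on the second. By \eqref{M1} this is a half-braiding,
so we have an extension $0\to\uu\to N\to\one\to0$ in the Drinfeld center $\Z(\B)$. The center of a fusion category is semisimple \cite[Theorem 9.3.2]{EGNO15}.
Hence there is a section $(f,\id):\one\to N$ in $\Z(\B)$. This means that $c_{\uu,Y}(f\ot\id)+\delta_Y=\id\ot f$. By naturality of $c$ we get $\delta_Y=0$.
\end{proof}

Conditions \eqref{M2} and \eqref{M3} are now vacuous. So $r$ is the transpose of an arbitrary morphism $V\ot V\to\one$ fixed by $c_{V,V}$, which we also denote by $r$.
In terms of $\Rep(K,z)$ it is a $K$-invariant alternating form, and $\Sym V$ is the exterior algebra.
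Since $\uu$ is abelian, $t=r_{12}$ satisfies $[t_{12},t_{23}]=0$, and therefore $\Phi(t_{12},t_{23})=1$. Thus the category is $\C(\B,V,r)$.

A surjective tensor functor between finite tensor categories preserves projective objects \cite[Theorem 2.5]{EO04}. Hence the image of a fusion category
in a finite tensor category has a projective unit object, and so it is semisimple. Thus all braided tensor functors between finite Chevalley categories are admissible.
In \eqref{relation} we have $x=0$, because $\Sym^nG(\uu)=0$ for large $n$ and so $\one$ is not a summand of $G(\uu)$.
Taking for $f$ the transpose of $\varphi$, we deduce Theorem~\ref{Thm 3} from Theorem~\ref{Thm 2}. \qed

\begin{corollary}
\label{autoequivalences}
Let $\Aut(V,r)$ be the group of automorphisms of $V$ that preserve $r$. There is an exact sequence
\[
\Aut_\ot(\id_\B)\to\Aut(V,r)\to\Aut^{br}(\C(\B,V,r))\to\Aut^{br}(\B).
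\]
The image of the last map is the stabilizer of the isomorphism class of $(V,r)$.
\end{corollary}

\begin{corollary}
As a tensor category, $\C(\B,V,r)$ does not depend on $r$. It has a fiber functor if and only if $\B$ has one.
A finite dimensional co-quasitriangular Hopf algebra $H$ whose coradical $H_0$ is a Hopf subalgebra is a $2$-cocycle deformation of a bosonization $\Sym(V)\#H_0$.
\end{corollary}
\begin{proof}
The inclusion $\B\to\C(\B,V,r)$ and the forgetful functor in the opposite direction are both tensor functors. For $\B=\Corep(H_0)$ we obtain a tensor equivalence
$\Corep(H)\cong\Corep(\Sym(V)\#H_0)$. Finite dimensional Hopf algebras with tensor equivalent categories of comodules are cocycle deformations of each other \cite{Sch96}.
\end{proof}

\section{The symmetric center and ribbon structures of $\C(\B,V,r)$}
\label{Center}

The next two statements extend \cite[Sections 5 and 6]{BN17}. Let $V^\perp\subset V$ be the radical of $r$.

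\begin{proposition}
We have $\Z_{sym}(\C(\B,V,r))=\C(\Z_{sym}(\B),V^\perp,0)$. In particular, a finite Chevalley category with trivial symmetric center is semisimple.
\end{proposition}
\begin{proof}
The squared braiding is $\mu\circ e^t$, where $\mu$ is computed in $\B$, and $t$ vanishes if one argument is semisimple. So $X$ centralizes $\B$ if and only if
its underlying object lies in $\E$. Such an $X$ is transparent if and only if $t_{X,-}=0$. By Lemma~\ref{Yoneda}(i) this means that $\lambda_X$ takes values in $V^\perp\ot X$.
If $\E$ is trivial, then $V=0$.
\end{proof}

\begin{proposition}
\label{ribbon}
Restriction is a bijection from ribbon structures on $\C(\B,V,r)$ to ribbon structures $\theta$ on $\B$ with $\theta_V=\id_V$.
\end{proposition}
\begin{proof}
Every simple summand of $V$ has a non-split extension by $\one$ inside $\Sym V$. So a ribbon structure on $\C(\B,V,r)$ is the identity on $V$.
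Conversely, if $\theta_V=\id_V$, then $\theta$ commutes with all coactions. Let $\kappa_X$ be the action of both legs of $r$ on $X$.
It is a nilpotent natural endomorphism satisfying $\kappa_{X^*}=\kappa_X^*$ and $\kappa_{X\ot X'}=\kappa_X\ot\id+\id\ot\kappa_{X'}+2t$.
Hence $\theta e^{\kappa/2}$ is a ribbon structure extending $\theta$. Two extensions differ by a tensor automorphism of the identity functor that is trivial on $\B$.
This automorphism is trivial by Lemma~\ref{Yoneda}(ii), since $\Hom(\one,\uu)=0$.
\end{proof}

\section{Pointed categories}
\label{Pointed}

By \cite{JS93}, a pointed semisimple braided category is equivalent to $\C(\Gamma,q)$ for an abelian group $\Gamma$, written additively, and a quadratic form $q:\Gamma\to k^\times$.
Isomorphism classes of braided tensor functors correspond to homomorphisms $\alpha:\Gamma\to\Gamma'$ with $q'\alpha=q$. The functor $\alpha_*$ attached to $\alpha$ has
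automorphism group $\widehat\Gamma=\Hom(\Gamma,k^\times)$.
Let $\Gamma^\perp$ be the radical of the bicharacter $b(g,h)=q(g+h)q(g)^{-1}q(h)^{-1}$. Then $q$ restricts to a homomorphism $\Gamma^\perp\to\{\pm1\}$, and
$\E$ is the category of $\Gamma^\perp$-graded spaces with parity given by $q$. Theorems~\ref{Thm 1} and~\ref{Thm 3} take the following form.

\begin{corollary}
Equivalence classes of pointed braided tensor categories correspond bijectively to isomorphism classes of tuples $(\Gamma,q,\uu,\delta,r)$, where
\begin{enumerate}
\item[(i)] $q$ is a quadratic form on an abelian group $\Gamma$;
\item[(ii)] $\uu=\prod_{g\in\Gamma^\perp}\uu_g$ is a graded pronilpotent Lie superalgebra in which $\uu_g$ has parity $q(g)$;
\item[(iii)] $\delta:\Gamma\to\uu_0$ is a homomorphism with values in the center of $\uu$;
\item[(iv)] $r\in\uu\,\widehat\ot\,\uu$ is supersymmetric of degree $0$, and
\[
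[x\ot1+1\ot x,\,r]=x\ot\delta(g)+\delta(g)\ot x,\qquad x\in\uu_g.
\]
\end{enumerate}
\end{corollary}

\begin{example}
Let $\Gamma=\mathbb{Z}$ and $q(n)=\xi^{n^2}$, where $\xi$ is a root of unity of odd order $\ell>1$. Then $\Gamma^\perp=\ell\mathbb{Z}$.
Let $\uu$ be the Heisenberg Lie algebra with basis $x,y,z=[x,y]$ in degrees $\ell,-\ell,0$. Put $r=x\ot y+y\ot x$ and $\delta(n)=(n/\ell)z$.
These data satisfy (i)--(iv). The resulting pointed category is neither finite nor quasisymmetric, and $r$ is not $\uu$-invariant.
\end{example}

\begin{corollary}
\label{finite pointed}
Finite pointed braided tensor categories and isomorphism classes of braided tensor functors form a category equivalent to the following one.
Its objects are quadruples $(\Gamma,q,V,r)$, where $q$ is any quadratic form on a finite abelian group $\Gamma$, $V$ is a finite dimensional space graded by
$\{g\in\Gamma^\perp\mid q(g)=-1\}$, and $r$ is an alternating form of degree $0$ on $V$.
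Its morphisms are pairs $(\alpha,f)$, where $q'\alpha=q$ and $f:\alpha_*V\to V'$ satisfies $r'\circ(f\ot f)=\alpha_*r$, taken modulo the action of $\widehat\Gamma$ on $V$.
\end{corollary}

All these finite categories are ribbon. Indeed, if $2g\in\Gamma^\perp$, then $q(2g)=b(2g,g)=1$. So $q|_{\Gamma^\perp}$ extends to a homomorphism $\gamma:\Gamma\to\{\pm1\}$,
and Proposition~\ref{ribbon} applies to $\theta=q\gamma$.

\begin{remark}
\label{correction}
Restricting Corollary~\ref{finite pointed} to diagonalizable $q$ and to equivalences gives \cite[Theorem 1.2]{BN17}, with one change.
In the preprint version cited here, $(\alpha,f)$ is identified only with $(\alpha,-f)$, whereas one has to divide by all of $\widehat\Gamma$.
For example, let $\Gamma=(\mathbb{Z}/2\mathbb{Z})^2$, let $q$ be a non-trivial character, and let $V$ be the sum of symplectic spaces of dimensions $2$ and $4$
placed in the two odd degrees. Corollary~\ref{autoequivalences} gives $\Aut^{br}=PSp_2\times PSp_4$, and not $(Sp_2\times Sp_4)/\{\pm1\}$.
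\end{remark}

\end{document}
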